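\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{The Coutin--Qian exponent is the uniqueness threshold\\ for Gaussian time change equations}
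\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study differential equations in which each component of a Gaussian process is read at its own clock, with clock speeds that depend on the solution. These are ordinary differential equations with a continuous vector field, so no rough integral is needed to define them. We prove that they are nevertheless governed by the exponent $\frac14$ of Gaussian rough path theory. For fractional Brownian motion, almost surely all smooth equations with positive speeds have unique solutions if and only if $H>\frac14$. For $\frac14<H\le\frac12$ they generate flows of class $C^\gamma$ for every $\gamma<2H+\frac12$, which is sharp, and satisfy a Lipschitz distance bound in the uniform norm of the noise. For $H<\frac14$, one fixed smooth equation has a continuum of solutions, no non-anticipating solution and no Wong--Zakai limit.

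We apply the results to Kurtz's multiple time change equation and to transport by rough Gaussian waves.
\end{abstract}

\noindent\textbf{AMS classification:} 60G22, 60H10, 60L20, 34A12

\section{Introduction}

Lyons' theory \cite{L98} solves an equation driven by an irregular signal once the first few iterated integrals of the signal are known. For fractional Brownian motion with Hurst parameter $H$, Coutin and Qian \cite{CQ02} proved that the iterated integrals of the dyadic piecewise linear approximations converge when $H>\frac14$, and that the area fails to converge when $H\le\frac14$. Friz and Victoir \cite{FV10G} extended the construction to covariances of finite $\rho$-variation with $\rho<2$; the fractional case is $\rho=\frac1{2H}$. The distance between two such lifts is bounded by a power of the $L^2$ distance between the processes. Riedel and Xu \cite{RX13} obtained powers close to $3-2\rho$ from the first two levels alone, and Friz and Riedel \cite{FR14} obtained powers close to $2-\rho$. The latter exponent vanishes at $H=\frac14$. From there on no local square integrable lift exists \cite{CF26}.

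All these results concern the existence of an integral. One may ask whether $\frac14$ also decides the behaviour of equations whose meaning is never in doubt. In this article we show that it does.

For a continuous path $X\colon\R\to\R^d$ and $z\in\R^n$, $n\ge d$, write $X(z)=(X^1(z^1),\dots,X^d(z^d))$. We consider
\begin{equation}\label{ode}
\dot z_t=F\big(z_t,X(z_t)\big).
\end{equation}
The coordinates $z^1,\dots,z^d$ are the \emph{clocks}. We call $F\colon\R^n\times\R^d\to\R^n$, and the equation, \emph{admissible} if $F$ is bounded and $C^\infty$ and $F^1,\dots,F^d>0$. Global solutions exist by Peano's theorem. The basic example is the multiple time change equation
\begin{equation}\label{kurtz}
Y_t=y_0+\int_0^tV(Y_s)\,ds+\sum_{a=1}^d e_a\,X^a\Big(\int_0^t\beta_a(Y_s)\,ds\Big),
\end{equation}
with fixed vectors $e_a$. For Brownian $X$ it arises as the diffusion approximation of density dependent Markov chains (\cite{K80}, \cite[Chapters 6 and 11]{EK86}).

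With one clock, uniqueness holds for every continuous $X$, since the clock can serve as the time variable. To see what changes with two clocks, let one run ahead of the other by an amount $r$. The equation then involves integrals such as
\[
A(r)=\int_0^1X^1(t)\,X^2(t+r)\,dt .
\]
Formally $A'(0)=\int X^1\,dX^2$, so the stability of \eqref{ode} depends on a L\'evy area which does not appear in the equation. For fractional Brownian motion with $H<\frac12$, the small scale fluctuations of $A$ have size $|r|^{2H+1/2}$, and this exponent crosses $1$ at $H=\frac14$. The argument is only heuristic. The area that is really needed is that of $t\mapsto X(z_t)$. This process is not Gaussian, and it is not even well defined before uniqueness is known. In particular, the distance bounds quoted above do not apply to it.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $X$ be a fractional Brownian motion in $\R^d$, $d\ge2$, with Hurst parameter $H\in(0,1)$.
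\begin{enumerate}
\item If $H>\frac14$, then almost surely every admissible equation has exactly one solution from every initial point.
\item If $H\le\frac14$, then almost surely some admissible equation has two different solutions from the origin.
\end{enumerate}
\end{theorem}

Both halves have stronger forms. We say that $X$ satisfies \emph{condition $(S_H)$} if its components are independent, continuous, centred Gaussian processes with stationary increments whose spectral measures $\mu_a$ obey
\[
\sup_{\lambda\ge1}\ \lambda^{1+2H}\mu_a([\lambda,\lambda+1])<\infty .
\]

\begin{theorem}\label{positive}
Let $X$ satisfy $(S_H)$ with $\frac14<H\le\frac12$. On one event of probability one, the following holds for every $n\ge d$ and every admissible $F$.
\begin{enumerate}
\item Equation \eqref{ode} has exactly one solution from every initial point. Its time $t$ maps are diffeomorphisms of $\R^n$, locally of class $C^\gamma$ for every $\gamma<2H+\frac12$.
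\item For $R_0,T_0>0$ there is $C=C(X,F,R_0,T_0)$ with the following property. If $\tilde X$ is any continuous path, $\tilde z$ is any solution driven by $\tilde X$, and $|z_0|,|\tilde z_0|\le R_0$, then
\begin{equation}\label{distance}
\sup_{0\le t\le T_0}|z_t-\tilde z_t|\le C\Big(|z_0-\tilde z_0|+\sup_{|u|\le R_0+T_0\|F\|_\infty}|X(u)-\tilde X(u)|\Big).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{negative}
There is a deterministic admissible $F$, with $d=2$, $n=3$ and $F^1,F^2\in[\frac12,\frac32]$, with the following properties. Let $X$ be a fractional Brownian motion with any $H<\frac14$, and let $z_0=0$.
\begin{enumerate}
\item Almost surely, \eqref{ode} has a continuum of solutions.
\item No solution is non-anticipating, even in the weak sense that $z_t$ is measurable with respect to the completion of $\sigma(X(u):u\le2t)$ for every $t$.
\item Along no sequence of deterministic partitions with mesh tending to zero do the piecewise linear Wong--Zakai approximations converge in probability in $C([0,1],\R^3)$.
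\end{enumerate}
\end{theorem}

Kurtz \cite[Example 3.8]{K14} records that no general pathwise uniqueness theorem for \eqref{kurtz} was known with more than one clock, even for Brownian motion. The affine case is treated in \cite{CPU17}. The deterministic transversality criteria of \cite{B88,CT18} ask for bounded directional variation, or for a Lipschitz condition along a single foliation, and neither holds here. The closest work is that of Colombo, Hess-Childs and Rowan \cite{CHR26}. They consider random velocity fields that are sums of independent scales, and find a uniqueness threshold at H\"older exponent $\frac12$. We share with them the principle that a trajectory averages the small scales across which it is swept. In \eqref{ode} the first order effect of each scale is a total derivative, and the threshold comes from the second order terms.

We remove the first order term by a change of variables and add the scales one at a time on shrinking complex neighbourhoods. This technique, including the approximation of $F$ by analytic functions, comes from KAM theory \cite{M66}. Deducing uniqueness from the regularity of a flow is an idea used in \cite{S16}. The counterexamples amplify a separation through infinitely many stages accumulating at time zero, as do those of Hess-Childs and Rowan \cite{HR26} for additive noise. The absence of a non-anticipating solution is in the spirit of Tsirelson's example \cite{T75}.

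\begin{remark}
As in rough path theory, the null set in Theorem \ref{positive} does not depend on the equation. The exponent $2H+\frac12$ cannot be raised (Remark \ref{sharp}). H\"older regularity together with a rough path lift would not suffice (Remark \ref{holder}).
\end{remark}

\begin{remark}
The equation in the second part of Theorem \ref{main} depends on the sample path. At $H=\frac14$ we do not know whether uniqueness can fail with positive probability for a deterministic equation. We also do not know whether $(S_H)$ can be replaced by finite $\rho$-variation of the covariance.
\end{remark}

Section 2 collects the Gaussian tools. Section 3 contains the main estimates and the proof of Theorem \ref{positive}. Section 4 proves Theorem \ref{negative} and completes the proof of Theorem \ref{main}. Two applications follow in Section 5, and a deterministic lemma is proved in the appendix.

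\medskip

\textsc{Notations.} We write $|\cdot|$ for Euclidean and operator norms. The indices $a,c$ run over $1,\dots,d$, and $\partial_a$ is the derivative in the noise variable $x^a$ of a function of $(z,x)$. Constants $C$, and those implicit in $O(\cdot)$, may change from line to line. They never depend on the scale under consideration.

\section{Elements from Gaussian analysis}

Fractional Brownian motion has spectral density proportional to $|\lambda|^{-1-2H}$, so it satisfies $(S_{H\wedge1/2})$. The stationary Ornstein--Uhlenbeck process satisfies $(S_{1/2})$. Atoms are allowed. For instance, the stationary solution of $d\psi=-(1+(-\partial_x^2)^s)\psi\,dt+dW$ on the circle has, at a fixed time, spectral weights proportional to $(1+|k|^{2s})^{-1}$. Theorem \ref{positive} therefore applies to it for $s>\frac34$, the range in which its spatial lift is constructed in \cite{FGGR16}.

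We use three standard facts. Let $Y$ be a real polynomial functional of a Gaussian process, with Cameron--Martin space $\mathcal H$.
\begin{itemize}
\item[(G1)] $\operatorname{Var}Y\le\E\sup_{\|h\|_{\mathcal H}\le1}|D_hY|^2$, where $D_h$ is the derivative in direction $h$ (the Poincar\'e inequality, \cite{B98}).
\item[(G2)] If $Y$ has degree at most $3$, then $\P(|Y|>x|Y|_{L^2})\le C\exp(-x^{2/3}/C)$ (\cite[Theorem 6.7]{J97}).
\item[(G3)] If $Y$ has degree at most $2$ in finitely many independent standard Gaussians, then $\P(|Y|\le x|Y|_{L^2})\le Cx^{1/2}$, with $C$ absolute (\cite[Theorem 8]{CW01}).
\end{itemize}

In this section and the next, $X$ satisfies $(S_H)$ with $\frac14<H\le\frac12$. Splitting the spectral representation gives
\[
X=S+\sum_{j\ge0}\xi_j .
\]
Here $S$ has smooth paths, and the $\xi_j^a$ are independent stationary processes whose spectral measures are the restrictions of $\mu_a$ to $2^j\le|\lambda|<2^{j+1}$. Each $\xi^a_j$ extends to an entire function. It has a stationary primitive, denoted $\Xi_j^a$ or $(\xi_j^a)^{(-1)}$. Put
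\[
X_j=\sum_{i<j}\xi_i,\qquad \F_j=\sigma(\xi_i:i<j),\qquad s_j^a=\E\,\xi_j^a(0)^2,\qquad \bar s_j^a=\sum_{i\ge j}s_i^a .
\]
Stationarity and analytic continuation give, for all $u\in\C$,
\begin{equation}\label{cov}
\E\,\xi_j^a(u)^2=s_j^a,\qquad \E\big[\xi_j^a(u)\Xi_j^a(u)\big]=0,\qquad \E\big[(\xi_j^a)'(u)\Xi_j^a(u)\big]=-s_j^a ,
\end{equation}
and $\E\,\Xi_j^a(u)^2$ does not depend on $u$. Fix $\alpha\in(\frac14,H)$ and an integer $L$, and always write
\[
N=2^j,\qquad \eps=N^{-\alpha},\qquad \Rcal_j=\{u\in\C:|\Re u|<L,\ |\Im u|<8/N\}.
\]
Note that $\bar s_j^a\le C\eps^2$.

\begin{lemma}\label{sizes}
Almost surely, for all large $j$, the following bounds hold on $\Rcal_j$:
\begin{align}
|X_j^{(k)}|&\le N^k\eps,\qquad k=1,2,3,\label{low}\\
|\xi_j^{(k)}|&\le N^k\eps,\qquad k=-1,0,\dots,3.\label{high}
\end{align}
\end{lemma}

\begin{proof}
For $|\Im u|\le9/N$ we have
\begin{equation}\label{pointvar}
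\E|(\xi_j^a)^{(k)}(u)|^2=\int_{N\le|\lambda|<2N}|\lambda|^{2k}e^{-2\lambda\Im u}\,\mu_a(d\lambda)\le CN^{2k-2H}.
\end{equation}
The mean value inequality on discs of radius $1/N$ gives $\E\sup_{\Rcal_j}|\xi_j^{(k)}|^q\le C_qN^{1+q(k-H)}$ for every $q\ge2$. Let $\alpha<\alpha'<H$. By the Borel--Cantelli lemma, $\sup_jN^{\alpha'-k}\sup_{\Rcal_j}|\xi_j^{(k)}|$ is almost surely finite. This proves \eqref{high}. Summing over $i<j$ proves \eqref{low}, because $\Rcal_j\subset\Rcal_i$.
\end{proof}

The next lemma expresses the averaging produced by a clock that keeps moving.

\begin{lemma}\label{curve}
Let $u_t$ be a $C^1$ curve in $\{|\Re u|\le L-1,\ |\Im u|\le4/N\}$ with $\Re\dot u_t\ge v>0$. If $h$ lies in the unit ball of the Cameron--Martin space of $\xi_j^a$, then
\[
\int|h^{(k)}(u_t)|^2\,dt\le Cv^{-1}N^{2k-1-2H},\qquad k=-1,\dots,2,
\]
where $h^{(-1)}$ is the shift that $h$ induces on $\Xi_j^a$.
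\end{lemma}

\begin{proof}
Let $\mu$ be the spectral measure of $\xi_j^a$. It gives mass at most $CN^{-1-2H}$ to each unit interval. For $|y|\le8/N$ we can write $h^{(k)}(x+iy)=\int e^{i\lambda x}g(\lambda)\,\mu(d\lambda)$ with $\|g\|_{L^2(\mu)}\le CN^k$. By Schur's test,
\[
\int_\R e^{-x^2}|h^{(k)}(x+iy)|^2dx=\sqrt\pi\iint e^{-(\lambda-\lambda')^2/4}g(\lambda)\overline{g(\lambda')}\,\mu(d\lambda)\mu(d\lambda')\le CN^{2k-1-2H}.
\]
Hence the area integral of $|h^{(k)}|^2$ over $\Rcal_j$ is at most $CN^{2k-2-2H}$. Now bound $|h^{(k)}(u_t)|^2$ by its mean over the disc of radius $1/N$ about $u_t$. A given point lies in that disc for a set of times of measure at most $2/(vN)$, and the claim follows.
\end{proof}

\section{Main estimates}

Fix $n\ge d$ and $1<\gamma<2H+\frac12$. Choose $\alpha\in(\frac14,H)$ and $\sigma\in(0,\frac14]$ with $2\alpha+\frac12-\sigma>\gamma$, and set
\[
\eta=\eps^2N^{-1/2},\qquad \delta=N^\sigma\eta,\qquad \kappa=\frac{\sigma}{2(n+d)}\le\frac1{16}.
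\]
Since $\frac14<\alpha<\frac12$,
\begin{equation}\label{small}
\max\{\eps^4,\ \eps/N,\ N^{-2}\}\le\eta,\qquad \sum_jN^\gamma\delta<\infty .
\end{equation}
We will show that adding the block $\xi_j$ moves the flow by $O(\delta)$, which is much less than the wavelength $1/N$ of the block.

Fix also positive integers $R$, $M$ and $L\ge R+4$. Let $K\subset\R^n$ be the closed ball of radius $R$ about the origin, and put
\begin{gather*}
K(\varrho)=\{z\in\C^n:\operatorname{dist}(z,K)<\varrho/N\},\qquad \Sigma_j=\{y\in\C^{n+d}:|\Im y|\le N^{-\kappa}\},\\
\U_j=\{z\in\C^n:|\Re z|<L-1,\ |\Im z|<4/N\},\qquad \V_j=\{z\in\C^n:|\Re z|<L,\ |\Im z|<8/N\}.
\end{gather*}
These sets are convex. Constants may depend on the parameters just fixed and on the law of $X$, and on nothing else.

\subsection{Removing the first order term}

In order to treat all equations at once, we use a finite family of coefficients at each scale. Let $\Pcal_j$ be the set of trigonometric polynomials $f\colon\R^{n+d}\to\R^n$, of period $4L$ in each variable, such that:
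\begin{itemize}
\item the degree in each variable is at most $N^\kappa$;
\item the Fourier coefficients have real and imaginary parts in $N^{-3}\Z$;
\item on $\Sigma_j$, the derivatives of orders $0$ to $4$ are bounded by $M$, and $\Re f^a\ge1/M$ for $a\le d$.
\end{itemize}
Counting coefficients gives
\begin{equation}\label{count}
\#\Pcal_j\le\exp(CN^{\sigma/2}\log N).
\end{equation}

\begin{lemma}\label{approx}
Let $F$ be admissible and $4L$-periodic. For a suitable $M$ and all large $j$ there are $f_j\in\Pcal_j$ such that $f_j\to F$ uniformly on $\R^{n+d}$ and
\begin{equation}\label{close}
|D^k(f_{j+1}-f_j)|\le N^{-2}\quad\text{on }\Sigma_{j+1},\qquad k=0,1,2.
\end{equation}
\end{lemma}

\begin{proof}
Truncate the Fourier series at degree $N^\kappa$ and round the real and imaginary parts of the coefficients towards zero. The retained exponentials are bounded on $\Sigma_j$, and the coefficients of $F$ decay faster than any power. The rounding changes the derivatives up to order four by $O(N^{-3+\kappa(n+d+4)})=o(N^{-2})$. This gives \eqref{close} and the upper bounds. The lower bound on $\Re f_j^a$ follows from $\min F^a>0$, since the width of $\Sigma_j$ tends to zero.
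\end{proof}

For $f\in\Pcal_j$ define the $\C^n$-valued functions
\[
g_a=\frac{\partial_af}{f^a},\qquad G_a=\tfrac12\partial_a^2f-g_a^a\,\partial_af ,
\]
and the vector fields
\[
b(z)=\Big(f+\sum_a\bar s_j^aG_a\Big)(z,X_j(z)),\qquad b^+(z)=\Big(f+\sum_a\bar s_{j+1}^aG_a\Big)(z,X_{j+1}(z)).
\]
We write $b=b_j^f$ when the dependence matters. The correction accounts for the mean effect of the blocks that have not yet been added.

Let $\Omega_j\in\F_j$ be the event \eqref{low}. On $\Omega_j$ we have $|\Im X_j(z)|\le C\eps$ for $z\in\V_j$, so $(z,X_j(z))\in\Sigma_{j+1}$ when $j$ is large. Thus $b$ is holomorphic on $\V_j$, with
\begin{equation}\label{speed}
|b|\le2M,\qquad \Re b^a\ge\frac1{2M}.
\end{equation}
If \eqref{high} also holds, the same statements are true for $X_{j+1}$ and $b^+$ on $\V_j$.

\begin{prop}\label{normal}
Let $j$ be large and $f\in\Pcal_j$. On $\Omega_j$ there is a holomorphic map $Q\colon\U_j\to\C^n$ with the following properties.
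\begin{enumerate}
\item $Q(w)$ is a polynomial of degree at most $3$ in the variables $\zeta_k^a(w)=N^{H-k}(\xi_j^a)^{(k)}(w^a)$, $-1\le k\le2$. Its coefficients are $\F_j$-measurable and $O(\eps^2)$, and $\E[Q(w)\,|\,\F_j]=0$.
\item If \eqref{high} holds, then $|Q|\le C\eps^2$, and there is a holomorphic $\chi\colon\U_j\to\C^n$ with $|\chi|\le C\eps/N$, $|D\chi|\le C\eps$ and
\[
(I+D\chi(w))^{-1}\,b^+(w+\chi(w))=b(w)+Q(w)+O(\eta),\qquad w\in\U_j .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $U=X_j$, $\xi=\xi_j$ and $\Xi=\Xi_j$. The $a$-th components of these processes are evaluated at $w^a$. The functions $f,g_a,G_a$ and their derivatives are evaluated at $(w,U(w))$. Set
\[
\chi_1=\sum_ag_a\Xi^a,\qquad m^a=\tfrac12\sum_c(g_c^a)^2\,\E(\Xi^c)^2,\qquad \chi=\chi_1+\sum_ag_am^a(U^a)'.
\]
Thus $m^a=\frac12\E[(\chi_1^a)^2\,|\,\F_j]=O(\eps^2/N^2)$. Under \eqref{low} and \eqref{high} we have $\chi_1=O(\eps/N)$ and $\chi-\chi_1=O(\eps^3/N)$.

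\emph{Step 1: the expansion.} Differentiation gives $D\chi=B_1+B_2+B_3+O(\eps/N+\eps^4)$, where
\[
B_1v=\sum_ag_a\xi^av^a,\qquad B_2v=\sum_{a,c}\partial_cg_a\,\Xi^a(U^c)'v^c,\qquad B_3v=\sum_ag_am^a(U^a)''v^a ,
\]
and $B_i=O(\eps^i)$. Since $g_af^a=\partial_af$, we obtain from \eqref{small}
\begin{equation}\label{exp1}
D\chi\,b=\sum_a\partial_af\,\xi^a+B_2f+\sum_a\partial_af\,m^a(U^a)''+B_1\sum_a\bar s_j^aG_a+O(\eta).
\end{equation}
Taylor's formula gives
\[
(U^a+\xi^a)(w^a+\chi^a)=U^a+\xi^a+\Delta_2^a+\Delta_3^a+O(\eps^4),
\]
with $\Delta_2^a=(U^a+\xi^a)'\chi_1^a=O(\eps^2)$ and $\Delta_3^a=\frac12(U^a+\xi^a)''(\chi_1^a)^2=O(\eps^3)$. Insert this into $b^+(w+\chi)$ and expand to third order in the noise variable. The shift in the first argument of $f$ and $G_a$ costs $O(\eps/N)$. The only term of order $\eps$ is $\sum_a\partial_af\,\xi^a$, and it cancels against \eqref{exp1}. What remains is
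\[
b^+(w+\chi)-b-D\chi\,b=Q_2+Q_3+O(\eta),
\]
where
\begin{align*}
Q_2={}&\sum_a\partial_af\,\Delta_2^a+\tfrac12\sum_{a,c}\partial_a\partial_cf\,\xi^a\xi^c-\sum_as_j^aG_a-B_2f,\\
Q_3={}&\sum_a\partial_af\,\big(\Delta_3^a-m^a(U^a)''\big)+\sum_{a,c}\partial_a\partial_cf\,\Delta_2^a\,\xi^c+\tfrac16D_x^3f(\xi,\xi,\xi)\\
&+\sum_{a,c}\bar s_{j+1}^a\,\partial_cG_a\,\xi^c-B_1\sum_a\bar s_j^aG_a .
\end{align*}
Here $Q_i=O(\eps^i)$. Since $(I+D\chi)^{-1}=I-B_1+O(\eps^2)$, the second assertion holds with
\[
Q=Q_2+Q_3-B_1Q_2 .
\]
This formula defines $Q$ on all of $\Omega_j$. Its degree and the size of its coefficients can be read off from \eqref{low} and $N^{-H}\le\eps$.

\emph{Step 2: the mean.} Condition on $\F_j$. Monomials of odd degree in the new block have mean zero. By \eqref{cov} and the independence of the components,
\[
\E[Q_2\,|\,\F_j]=\sum_as_j^a\big(-g_a^a\,\partial_af+\tfrac12\partial_a^2f-G_a\big)=0 .
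\]
In $Q_3$, the first sum has mean zero by the choice of $m^a$. The even part of the second sum consists of multiples of $\Xi^a\xi^c$, which have mean zero by \eqref{cov}. The other terms of $Q_3$ are odd. Finally, the odd part of $Q_2$ is linear in $\Xi$. So the even part of $B_1Q_2$ also consists of multiples of $\Xi^a\xi^c$.
\end{proof}

\subsection{Averaging the second order term}

\begin{definition}
Let $f\in\Pcal_j$ and $T\le1$. The pair $(f,T)$ is \emph{regular at level $j$} if $\Omega_j$ occurs and, for $0\le t\le T$, the flow $\phi_t$ of $b_j^f$ is defined on $K(1)$, maps it into $\U_j$, and satisfies $|D\phi_t-I|\le\frac12$ there.
\end{definition}

For fixed $(f,T)$ this event belongs to $\F_j$.

\begin{prop}\label{average}
Almost surely, the following holds for all large $j$. For every pair $(f,T)$ that is regular at level $j$, all $0\le s<t\le T$ and all $w\in K(0.9)$,
\begin{equation}\label{avg}
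\Big|\int_s^t(D\phi_r(w))^{-1}Q(\phi_r(w))\,dr\Big|\le C\delta\,|t-s|^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Fix $f,w,s,t$, and call the integral $Y$. Condition on $\F_j$, on the event that $(f,t)$ is regular. The curve $y_r=\phi_r(w)$ and the matrices $D\phi_r(w)$ are then deterministic. By Proposition \ref{normal}, $Y$ is a centred polynomial of degree at most $3$ in $\xi_j$. If $h$ is a unit Cameron--Martin direction of $\xi_j$, the Cauchy--Schwarz inequality gives
\[
|D_hY|^2\le C\eps^4\int_s^t(1+|\zeta(y_r)|)^4\,dr\ \sum_{a}\sum_{k=-1}^2N^{2H-2k}\int_s^t|(h^a)^{(k)}(y_r^a)|^2\,dr .
\]
By \eqref{speed} and Lemma \ref{curve}, the double sum is at most $C/N$. By \eqref{pointvar}, $\zeta(y_r)$ has bounded moments. Applying (G1) to the real and imaginary parts of the components of $Y$, we find
\[
\E[|Y|^2\,|\,\F_j]\le C\eps^4N^{-1}|t-s|=C\eta^2|t-s| .
\]
By (G2), the conditional probability that $|Y|>\delta|t-s|^{1/2}$ is at most $C\exp(-N^{2\sigma/3}/C)$.

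Now let $f$ range over $\Pcal_j$, let $s,t$ range over $[0,1]\cap N^{-1}\Z$, and let $w$ range over an $N^{-2}$-net of $K(0.9)$ with at most $N^C$ points. By \eqref{count}, the total probability of failure is summable in $j$. So almost surely \eqref{avg} holds for all these choices once $j$ is large.

For large $j$ we also have \eqref{high}, and then the integrand is $O(\eps^2)$ on $K(1)$. By Cauchy's estimate it is $CN\eps^2$-Lipschitz on $K(0.9)$. If $t-s\le1/N$, the first bound already gives $|Y|\le C\eta|t-s|^{1/2}$. Otherwise, round $s$ and $t$ down to the grid and move $w$ to the net. The resulting error is $O(\eps^2/N)\le C\eta|t-s|^{1/2}$.
\end{proof}

\begin{prop}\label{step}
Almost surely, the following holds for all large $j$. Let $f_j\in\Pcal_j$ and $f_{j+1}\in\Pcal_{j+1}$ satisfy \eqref{close}, and let $(f_j,T)$ be regular at level $j$. Write $b_i=b_i^{f_i}$, and let $\phi^i$ be its flow. Then $\phi^{j+1}_t$ is defined on $K(\frac12)$ for $t\le T$, with values in $\V_j$, and
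\begin{equation}\label{increment}
|D^k(\phi_t^{j+1}-\phi_t^j)|\le CN^k\delta\quad\text{on }K(\tfrac12),\qquad k=0,1,2.
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{normal} with $f=f_j$, and put $\Phi(w)=w+\chi(w)$. By \eqref{close}, $b_{j+1}=b^++O(N^{-2})$ on $\V_j$. Therefore
\[
e:=(D\Phi)^{-1}\,b_{j+1}\circ\Phi-b_j=Q+O(\eta)\quad\text{on }\U_j .
\]
Define $v_t=(D\phi_t^j)^{-1}\,e\circ\phi_t^j$. By Proposition \ref{average}, on $K(0.9)$ we have
\[
|v_t|\le C\eps^2,\qquad \Big|\int_s^tv_r\,dr\Big|\le C\delta|t-s|^{1/2}.
\]
Both functions are holomorphic. On $K(0.8)$ their Lipschitz constants are therefore at most $CN$ and $CN\delta|t-s|^{1/2}$ respectively.

Let $z\in K(0.6)$. By the contraction principle, $z=\Phi(w)$ for some $w\in K(0.7)$ with $|w-z|\le C\eps/N$. Apply Lemma \ref{young} on the ball of radius $0.1/N$ about $w$, with $m=4j$. Its hypotheses hold for large $j$ because $jN\delta\to0$. It shows that the solution of $\dot\psi_t=v_t(\psi_t)$, $\psi_0=w$, exists on $[0,T]$ and satisfies $|\psi_t-w|\le C\delta$.

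The curve $\phi_t^j(\psi_t)$ is an integral curve of $b_j+e$. Hence $\Phi(\phi_t^j(\psi_t))$ is the integral curve of $b_{j+1}$ starting at $z$, and
\[
|\phi_t^{j+1}(z)-\phi_t^j(z)|\le\sup|\chi|+\tfrac32|\psi_t-z|\le C\delta .
\]
Cauchy's estimate now gives \eqref{increment}.
\end{proof}

\subsection{Proof of Theorem \ref{positive}}

\begin{proof}
We work on the event on which Lemma \ref{sizes} and Propositions \ref{average} and \ref{step} hold for all $n,R,L,M$ and all allowed rational $\gamma,\alpha,\sigma$. It has probability one and does not involve $F$. We may therefore replace $F$ by the admissible function $F(z,x+S(z))$, and $X,\tilde X$ by $X-S,\tilde X-S$. In other words, we may assume $S=0$.

Given $R_0$ and $T_0$, choose $R>R_0+T_0\|F\|_\infty$. Whatever the driving path, solutions with $|z_0|\le R_0$ stay in the interior of $K$ up to time $T_0$. Choose $L\ge R+4$ with $|X(z)|\le L$ on $K$. Using a cut-off function, interpolate between $F$ on $[-L,L]^{n+d}$ and the constant $(1,\dots,1)$ near the boundary of $[-2L,2L]^{n+d}$, and extend periodically. Let $f_j$ be the polynomials that Lemma \ref{approx} assigns to this periodic admissible function. Then $b_j=b_j^{f_j}$ converges uniformly on $K$ to $b_\infty(z)=F(z,X(z))$.

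\emph{Step 1: uniform bounds.} Choose $j_0$ so large that the preceding results apply for $j\ge j_0$ and that $C\sum_{j\ge j_0}N\delta\le\frac14$, with $C$ as in \eqref{increment}. Since $b_{j_0}$ is holomorphic and bounded on $\V_{j_0}$, there is $0<T\le\frac1{2M}$ such that $(f_{j_0},T)$ is regular at level $j_0$ and $|D\phi^{j_0}_t-I|\le\frac14$.

We claim that $(f_j,T)$ is regular at level $j$ for all $j\ge j_0$. Suppose this is known up to $j$. The set $K(1)$ of level $j+1$ is the set $K(\frac12)$ of level $j$. Summing \eqref{increment} gives $|D\phi_t^{j+1}-I|\le\frac12$ on it. The flow is real at real points, so $|\Im\phi_t^{j+1}(z)|\le\frac32|\Im z|<1/N$. Also $|\phi_t^{j+1}(z)|\le R+1+2MT<L-1$. Hence the flow stays in $\U_{j+1}$, which proves the claim.

By \eqref{increment} and interpolation, $\|\phi_t^{j+1}-\phi_t^j\|_{C^\gamma(K)}\le CN^\gamma\delta$. By \eqref{small}, $\phi_t^j$ converges in $C^\gamma(K)$, uniformly in $t\le T$, to a map $\phi_t$ with $|D\phi_t-I|\le\frac12$.

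\emph{Step 2: uniqueness and the distance bound.} Let $y$ be a $C^1$ curve in $K$ and let $t\le T$. Since $b_j$ is autonomous,
\[
\frac d{ds}\,\phi_{t-s}^j(y_s)=D\phi_{t-s}^j(y_s)\big(\dot y_s-b_j(y_s)\big).
\]
Integrating and letting $j\to\infty$ yields
\begin{equation}\label{defect}
|y_t-\phi_t(y_0)|\le\tfrac32\int_0^t|\dot y_s-b_\infty(y_s)|\,ds .
\end{equation}
So every solution of \eqref{ode} in $K$ equals $\phi_t(z_0)$ for $t\le T$. For a solution $\tilde z$ driven by $\tilde X$, the integrand in \eqref{defect} is at most $C|X(\tilde z_s)-\tilde X(\tilde z_s)|$, because $F$ is bounded and locally Lipschitz. Dividing $[0,T_0]$ into intervals of length at most $T$ proves uniqueness and \eqref{distance}.

On the ball of radius $R_0$, each time $t$ map is a finite composition of injective $C^\gamma$ maps with invertible derivatives. Since $R_0$ is arbitrary, it is an injective local diffeomorphism of $\R^n$. It is onto by Peano's theorem applied backwards in time.
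\end{proof}

\section{Non-uniqueness}

In this section $X=(X^1,X^2)$ is a fractional Brownian motion with $H\le\frac12$. We put $\beta=2H+\frac12$ and let $\G_t$ be the completion of $\sigma(X(u):u\le t)$. Further components can be accommodated by giving them clocks of unit speed.

Choose smooth functions $\theta,\vartheta\colon\R\to[0,1]$ such that $\theta$ is supported in $[2,5]$ and equals $1$ on $[3,4]$, while $\vartheta$ is supported in $[7,9]$ and has integral $1$. For $k\ge2$ set
\[
\ell_k=20^{-k},\qquad c_k=20^{-k^2},\qquad \theta_k(t)=\theta(t/\ell_k),\qquad \vartheta_k(t)=\ell_k^{-1}\vartheta(t/\ell_k).
\]
We call $[\ell_k,\ell_{k-1}]$ the $k$-th \emph{stage}. For a continuous function $r$, possibly constant, let
\[
A_k(r)=\int\theta_k(t)\,X^1(t)\,X^2(t+r(t))\,dt .
\]

\subsection{A lower bound for shifted integrals}

\begin{lemma}\label{anti}
Let $I\subset[3\ell_k,4\ell_k]$ be an interval, $0<\lambda\le|I|/6$ and $e_1,\dots,e_m\in\R$. Let $V$ be a random variable, and let $r_0,\dots,r_m$ be continuous functions that are bounded by $\ell_k/2$ and constant on $I$. Assume that $V$ and the $r_i$ are $\G_{\ell_k}$-measurable. Put
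\[
Y=V+A_k(r_0)+\sum_{i=1}^me_iA_k(r_i).
\]
Then, for all $x>0$ and with $C=C(H)$,
\[
\P\Big(|Y|\le x,\ \min_{i\ge1}|r_i-r_0|\ge3\lambda\text{ on }I\Big)\le C\Big(\frac{x}{|I|^{1/2}\lambda^\beta}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $h_p(t)=c\lambda^H(1-|t/\lambda-p|)_+$, for those integers $p$ for which the support lies in $[\ell_k,6\ell_k]$. For $h=\sum_py_ph_p$, the Cameron--Martin norm of fractional Brownian motion satisfies
\[
\|h\|_{\mathcal H}^2=C\int|\hat h(\omega)|^2|\omega|^{1+2H}d\omega\le C\|h\|_{L^2}^{1-2H}\|h'\|_{L^2}^{1+2H}\le Cc^2\sum_py_p^2 .
\]
Choose $c=c(H)$ so that $Cc^2\le1$. Then the covariance of $X^a$ minus $\sum_ph_p\otimes h_p$ is nonnegative definite. We may thus realise the process as
\[
X^a=\hat X^a+\sum_pg_p^ah_p,
\]
where the $g_p^a$ are independent standard Gaussians, independent of the continuous process $\hat X$. Since $X=\hat X$ up to time $\ell_k$, conditioning on $\hat X$ fixes $V$ and the $r_i$. It makes $Y$ a polynomial of degree at most two in the $g^a_p$.

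Assume the separation condition. At least $|I|/(2\lambda)$ of the functions $h_p$ are supported in $I$. For each of them choose an integer $q$ with $|q-p-r_0/\lambda|\le\frac12$, where $r_0$ is taken on $I$. The functions $h_p$ and $h_q(\cdot+r_i)$ have disjoint supports for $i\ge1$. So the coefficient of $g_p^1g_q^2$ in $Y$ is
\[
\int h_p(t)h_q(t+r_0)\,dt\ge\lambda^{2H+1}/C .
\]
The monomials $1$, $g_p^a$ and $g_p^1g_q^2$ are orthonormal. Hence $\E[Y^2\,|\,\hat X]\ge|I|\lambda^{4H+1}/C$, and (G3) concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{negative}}

Let $\Pi\colon\R\to[-2,2]$ be smooth with $\Pi(x)=x$ for $|x|\le1$. The functions $\mathsf a=\sum_{k\ge2}c_k\vartheta_k$ and $\mathsf b=\sum_{k\ge2}c_k\theta_k$ are smooth, and $0\le\mathsf a\le\frac1{400}$. Define
\[
F(z,x)=\big(1,\ 1+\mathsf a(z^1)\Pi(z^3),\ \mathsf b(z^1)\Pi(x^1x^2)\big).
\]
With $z_t=(t,\,t+r(t),\,p(t))$, equation \eqref{ode} becomes
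\begin{equation}\label{example}
\dot r=\mathsf a(t)\,\Pi(p),\qquad \dot p=\mathsf b(t)\,\Pi\big(X^1(t)X^2(t+r)\big).
\end{equation}
Write $(r_k,p_k)$ for the value at time $\ell_k$. During a stage, $p$ moves first with $r$ frozen, and then $r$ moves with $p$ frozen. Both are constant on $[\ell_k/2,\ell_k]$. In particular, solutions starting at a positive time are unique.

By a \emph{solution from $\ell_l$} we mean a solution on $[\ell_l,\infty)$ such that $(r_l,p_l)$ is $\G_{\ell_l}$-measurable, $|r_l|\le\ell_l/2$ and $|p_l|\le\frac12$. Such a solution satisfies $|p|\le1$ and $|r(t)|\le t/2$. The $k$-th stage reads $X$ only on $[\ell_k,6\ell_k]$, so $(r_k,p_k)$ is $\G_{\ell_k}$-measurable for $k\le l$.

Let $\Gamma_m=\{|X|\le\frac12\text{ on }[0,\ell_m]\}$, so that $\P(\Gamma_m)\to1$. On $\Gamma_m$ the cut-offs are inactive in the stages $k>m$, and
\begin{equation}\label{recursion}
p_{k-1}=p_k+c_kA_k(r_k),\qquad r_{k-1}=r_k+c_kp_{k-1}.
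\end{equation}
Now let $H<\frac14$, so that $\beta<1$. Choose $1<q<1/\beta$ and put $\lambda_k=\exp(-q^k)$.

\begin{lemma}\label{cascade}
There are numbers $\epsilon_m\to0$ such that, for $l>m$ and any two solutions from $\ell_l$,
\[
\P\big(|r_l-\tilde r_l|\ge3\lambda_l,\ |r_m-\tilde r_m|<3\lambda_m\big)\le\epsilon_m .
\]
\end{lemma}

\begin{proof}
We may take $m$ large. On $\Gamma_m$, for $m<k\le l$, the recursion \eqref{recursion} gives
\[
r_{k-1}-\tilde r_{k-1}=c_k^2\big(V_k+A_k(r_k)-A_k(\tilde r_k)\big),
\]
with $V_k$ measurable with respect to $\G_{\ell_k}$. Apply Lemma \ref{anti} with $I=[3\ell_k,4\ell_k]$ and $\lambda=\lambda_k$. The probability that $\Gamma_m$ occurs, $|r_k-\tilde r_k|\ge3\lambda_k$ and $|r_{k-1}-\tilde r_{k-1}|<3\lambda_{k-1}$ is at most
\[
C\Big(\frac{\lambda_{k-1}}{c_k^2\ell_k^{1/2}\lambda_k^\beta}\Big)^{1/2}=\exp\big(-\tfrac12(1-q\beta)q^{k-1}+O(k^2)\big).
\]
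Sum over $k>m$ and add $\P(\Gamma_m^c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
\emph{Part 1.} For large $l$, consider the solutions from $\ell_l$ with initial values $(0,0)$ and $(3\lambda_l,0)$, extended as constants to $[0,\ell_l]$. By Lemma \ref{cascade} and Fatou's lemma, with probability at least $1-\epsilon_m$ their $r$-components differ by at least $3\lambda_m$ at time $\ell_m$ for infinitely many $l$. All these curves are uniformly Lipschitz. The Arzel\`a--Ascoli theorem then gives two solutions from the origin that differ at time $\ell_m$. Letting $m\to\infty$ proves almost sure non-uniqueness. By Kneser's theorem \cite[Chapter II]{H64}, the values of the solutions at a given time form a connected set. So there is a continuum of solutions.

\emph{Part 2.} Suppose that $(r,p)$ is a non-anticipating solution, and regard it as a measurable function of $X$. Since it is constant on $[\ell_k/2,\ell_k]$, each $(r_k,p_k)$ is $\G_{\ell_k}$-measurable.

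Let $\varpi\colon\R\to[0,1]$ be smooth, supported in $[1,6]$ and equal to $1$ on $[\frac32,\frac{11}2]$. Put $h(t)=\lambda_l^{1/4}\varpi(t/\ell_{l+1})$. Then $\|h\|_{\mathcal H}=C\lambda_l^{1/4}\ell_{l+1}^{-H}\to0$ as $l\to\infty$. Let $(r^i,p^i)$, $i=1,2,3$, be the solution evaluated at $X+(h,0)$, $X+(0,h)$ and $X+(h,h)$. By the Cameron--Martin theorem these are almost surely well defined, and they solve the shifted equations.

The shift is supported in $[\ell_{l+1},6\ell_{l+1}]$. Therefore all three agree with $(r,p)$ at time $\ell_{l+1}$, and all three are solutions from $\ell_l$ of the unshifted equation. For large $l$, the recursion \eqref{recursion} and the bilinearity of $A_{l+1}$ in the noise give, on $\Gamma_l$,
\[
r_l^3-r_l^2-r_l^1+r_l=c_{l+1}^2\lambda_l^{1/2}\int\theta_{l+1}\ \ge\ 9\lambda_l .
\]
So $|r_l^i-r_l|\ge3\lambda_l$ for some $i$. Fix $m$ with $\epsilon_m\le\frac1{10}$. By Lemma \ref{cascade}, for all large $l$,
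\[
\P\big(\max_i|r_m^i-r_m|\ge3\lambda_m\big)\ge\P(\Gamma_l)-3\epsilon_m\ge\tfrac12 .
\]
On the other hand, every measurable function of $X$ is continuous in probability under Cameron--Martin shifts of vanishing norm. Indeed, it can be approximated in probability by bounded continuous functions, and the densities of the shifted laws are bounded in $L^2$. Thus $r_m^i\to r_m$ in probability as $l\to\infty$, a contradiction.

\emph{Part 3.} The clocks run at speed at most $\frac32$. So a Wong--Zakai approximation at time $t$ is $\G_{2t}$-measurable once the mesh is below $t/2$. A uniform limit in probability would be a non-anticipating solution, which Part 2 excludes.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
The first part follows from Theorem \ref{positive}. Let $H\le\frac14$. At $H=\frac14$ the argument of Lemma \ref{cascade} no longer amplifies a separation. We recover a gain by steering the second clock with a small smooth function adapted to the sample path. In this proof we set
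\[
\lambda_k=\exp(-k^3),\qquad J_k=\lceil\exp(k^{5/2})\rceil ,
\]
and $k$ is large.

\emph{Step 1: steering.} Divide $[3\ell_k,4\ell_k]$ into $J_k$ equal intervals. Let $\omega_i$ be rescaled copies of a fixed smooth bump with values in $[0,1]$, supported in the $i$-th interval and equal to $1$ on its middle third. For $s\in\{0,1\}^{J_k}$ put
\[
u^s=6\lambda_k\sum_is_i\omega_i,\qquad D(s)=A_k(u^s+3\lambda_k)-A_k(u^s).
\]
The supports of the bumps do not overlap, so $D(s)=D(0)+\sum_is_iY_i$, where
\[
Y_i=A_k(0)-A_k(3\lambda_k)-A_k(6\lambda_k\omega_i)+A_k(6\lambda_k\omega_i+3\lambda_k).
\]
On the middle third of the $i$-th interval the four shifts are $0$, $3\lambda_k$, $6\lambda_k$ and $9\lambda_k$. Since $\beta\le1$, Lemma \ref{anti} gives
\[
\P(|Y_i|\le x_k)\le Ck^{-2},\qquad x_k=k^{-4}\lambda_k(\ell_k/J_k)^{1/2}.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely for all large $k$ at least half of the $|Y_i|$ exceed $x_k$. Now $\max_sD(s)-\min_sD(s)=\sum_i|Y_i|$. So for some $s$ the function $u_k=u^s$ satisfies
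\begin{equation}\label{gain}
D_k:=A_k(u_k+3\lambda_k)-A_k(u_k),\qquad |D_k|\ge\tfrac14J_kx_k\ge\lambda_kJ_k^{1/3}.
\end{equation}

\emph{Step 2: the equation.} Fix such a sample path and define
\[
\pi_{k-1}=\frac{3(\lambda_{k-1}-\lambda_k)}{c_k},\qquad c_k'=\frac{\pi_{k-1}-\pi_k}{D_k},\qquad \bar A_k=\frac{A_k(u_k)}{\int\theta_k}.
\]
Both $\pi_{k-1}$ and $\pi_k$ are at most $\lambda_ke^{Ck^2}$. By \eqref{gain}, $|c_k'|\le c_k$ for large $k$. The numbers $\bar A_k$ are bounded. For every $m$ we have $\|u_k^{(m)}\|_\infty\le C_m\lambda_k(J_k/\ell_k)^m\to0$.

Choose $k_0$ so large that these bounds hold for $k\ge k_0$, that the cut-offs below are inactive in these stages, and that the smooth function $u=\sum_{k\ge k_0}u_k$ satisfies $|\dot u|\le\frac12$. Consider
\[
\dot r=\dot u(t)+\mathsf a(t)\Pi(p),\qquad \dot p=\sum_{k\ge k_0}c_k'\,\theta_k(t)\Big(\Pi\big(X^1(t)X^2(t+r)\big)-\bar A_k\Big).
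\]
In the variables $z=(t,t+r,p)$ this is an admissible equation.

Let $k\ge k_0$. Starting from $(0,0)$ at time $\ell_k$, we have $r=u_k$ on the support of $\theta_k$. So $p$ returns to zero, and the stage ends at $(0,0)$. Starting from $(3\lambda_k,\pi_k)$, we have $r=u_k+3\lambda_k$ on that support. So $p$ increases by $c_k'D_k=\pi_{k-1}-\pi_k$, and afterwards $r$ increases by $c_k\pi_{k-1}$. The stage ends at $(3\lambda_{k-1},\pi_{k-1})$. Concatenating the stages gives two different solutions, and both tend to the origin as $t\to0$.
\end{proof}

\begin{remark}\label{sharp}
Let $\frac14<H\le\frac12$ and $F=(1,1,\theta_k(z^1)\Pi(x^1x^2))$. If $k$ is large, the time one map sends $(0,r,0)$ to $(1,1+r,A_k(r))$ for small $r$. By Lemma \ref{anti}, for every $\gamma'>\beta$,
\[
\P\big(|A_k(0)-2A_k(3\lambda)+A_k(6\lambda)|\le\lambda^{\gamma'}\big)\to0\qquad\text{as }\lambda\to0 .
\]
So almost surely this flow is not of class $C^\gamma$ for any $\gamma>2H+\frac12$.
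\end{remark}

\begin{remark}\label{holder}
Let $0<\alpha<\frac12$, and let $\lambda_k=\exp(-k^3)$. The deterministic path
\[
X^1(t)=X^2(t)=\sum_{k\ge2}\lambda_k^\alpha\,\varpi(t/\ell_k)\cos(t/\lambda_k)
\]
is $\alpha$-H\"older. It takes values in a line, so it has a geometric lift with zero area. But
\[
A_k(3\lambda_k)-A_k(0)=\lambda_k^{2\alpha}\Big(\tfrac12(\cos3-1)\int\theta_k+O(\lambda_k)\Big).
\]
Hence $|D_k|\ge\lambda_kJ_k^{1/3}$ for large $k$, with $u_k=0$. Step 2 above then produces an admissible equation without uniqueness.
\end{remark}

\section{Applications}

\subsection{Multiple time change equations}

\begin{cor}
Let $X$ be a fractional Brownian motion with $H>\frac14$. Almost surely, the following holds for all $y_0$ and $e_a$ and all bounded smooth $V$ and $\beta_a>0$. Equation \eqref{kurtz} has exactly one continuous solution. If $X$ is replaced by its piecewise linear interpolation with mesh $1/k$, the solutions converge locally uniformly, and the clocks converge at rate $O(k^{-H}\sqrt{\log k})$.

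For $H<\frac14$, there is an equation \eqref{kurtz} with such coefficients and two clocks for which uniqueness fails almost surely.
\end{cor}

\begin{proof}
Put $\tau^a_t=\int_0^t\beta_a(Y_s)\,ds$ and $W_t=y_0+\int_0^tV(Y_s)\,ds$. Then $Y=W+\sum_ae_aX^a(\tau^a)$, and \eqref{kurtz} is equivalent to \eqref{ode} for $z=(\tau,W)$ with
\[
F(z,x)=(\beta_1,\dots,\beta_d,V)\Big(W+\sum_ae_ax^a\Big).
\]
Theorem \ref{positive} applies. The rate follows from \eqref{distance} and the modulus of continuity of $X$.

For the last claim, let $F$ be as in Theorem \ref{negative}. The process $Y=(z,X(z))$ solves an equation of the form \eqref{kurtz} with $\beta_a=F^a$ and $V=(F,0)$.
\end{proof}

\subsection{Transport by Gaussian waves}

Fix $k_a\in\R^m$ and $\nu_a\in\R$, and consider a velocity field built from finitely many travelling waves,
\[
v(t,y)=f\big(t,y,X^1(k_1\cdot y-\nu_1t),\dots,X^d(k_d\cdot y-\nu_dt)\big).
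\]
In general it is no more regular than $X$.

\begin{cor}
Let $X$ satisfy $(S_H)$ with $\frac14<H\le\frac12$. Almost surely, the following holds for all $k_a,\nu_a$ and every bounded smooth $f$ such that none of the functions $k_a\cdot f-\nu_a$ vanishes anywhere. The equation $\dot y=v(t,y)$ generates a flow of diffeomorphisms, locally of class $C^\gamma$ for every $\gamma<2H+\frac12$.
\end{cor}

\begin{proof}
Condition $(S_H)$ is preserved if any component of $X$ is reversed in time. Applying Theorem \ref{positive} to the $2^d$ resulting processes, we may assume that $k_a\cdot f-\nu_a>0$ for all $a$. Put $z^a=k_a\cdot y-\nu_at$. The vector $(z^1,\dots,z^d,t,y)$ solves an admissible equation, whose flow preserves the subspace defined by these relations.
\end{proof}

The hypothesis says that the particle never keeps pace with one of the waves. It holds, for instance, for a subsonic particle moved by a solution $X^1(y-t)+X^2(y+t)$ of the one dimensional wave equation. For waves with the Kolmogorov exponent $H=\frac13$, the flow is $C^\gamma$ for every $\gamma<\frac76$. This lies below the threshold $\frac12$ found in \cite{CHR26} for multiscale random fields.

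\section{Appendix}

The following lemma is a nonlinear Young estimate in the spirit of \cite{CG16}, at the critical exponent. The dyadic sum diverges logarithmically, and we stop it by means of a second, cruder bound. The same device is used in the third level estimate of \cite{RX13}.

\begin{lemma}\label{young}
Let $B\subset\C^n$ be the closed ball of radius $\varrho$ about $w$, let $T\le1$, and let $v\colon[0,T]\times B\to\C^n$ be continuous. Assume that for $x,y\in B$ and $0\le s<t\le T$,
\begin{gather*}
\Big|\int_s^tv_r(x)\,dr\Big|\le\delta|t-s|^{1/2},\qquad |v_t(x)-v_t(y)|\le\Lambda'|x-y|,\\
\Big|\int_s^t\big(v_r(x)-v_r(y)\big)\,dr\Big|\le\Lambda|x-y|\,|t-s|^{1/2}.
\end{gather*}
Suppose that $2\delta<\varrho$ and that $m\Lambda+2^{-m/2}\Lambda'\le\frac12$ for some integer $m\ge1$. Then the solution of $\dot\psi_t=v_t(\psi_t)$, $\psi_0=w$, exists on $[0,T]$ and satisfies $|\psi_t-w|\le2\delta$.
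\end{lemma}

\begin{proof}
Let $[\psi]$ be the $\frac12$-H\"older seminorm of $\psi$ up to the first time it reaches $\partial B$, or up to $T$ if it never does. It is finite because $\psi$ is $C^1$. Fix $s<t$ in this interval. Divide $[s,t]$ into $2^i$ equal intervals $[u,u']$, and put
\[
S_i=\sum_{[u,u']}\int_u^{u'}v_r(\psi_u)\,dr .
\]
The three assumptions give
\[
|S_0|\le\delta|t-s|^{1/2},\qquad |\psi_t-\psi_s-S_m|\le\Lambda'[\psi]\,2^{-m/2}|t-s|^{3/2},\qquad |S_{i+1}-S_i|\le\Lambda[\psi]\,|t-s| .
\]
Adding these bounds yields $[\psi]\le\delta+\frac12[\psi]$. Hence $|\psi_t-w|\le2\delta<\varrho$, and the boundary is never reached.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B98} V.~I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.

\bibitem{B88} A. Bressan, Unique solutions for a class of discontinuous differential equations, \emph{Proc. Amer. Math. Soc.} 104 (1988).

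\bibitem{CPU17} M.~E. Caballero, J.~L. P\'erez Garmendia and G. Uribe Bravo, Affine processes on $\R_+^m\times\R^n$ and multiparameter time changes, arXiv:1501.03122.

\bibitem{CW01} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$, \emph{Math. Res. Lett.} 8 (2001).

\bibitem{CG16} R. Catellier and M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem{CF26} I. Chevyrev and E. Ferrucci, Locality of rough path lifts, arXiv:2606.21049.

\bibitem{CT18} J.~\'A. Cid and F.~A.~F. Tojo, A Lipschitz condition along a transversal foliation implies local uniqueness for ODEs, arXiv:1801.01724.

\bibitem{CHR26} M. Colombo, E. Hess-Childs and K. Rowan, Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields, arXiv:2608.05931.

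\bibitem{CQ02} L. Coutin and Z. Qian, Stochastic analysis, rough path analysis and fractional Brownian motions, \emph{Probab. Theory Related Fields} 122 (2002).

\bibitem{EK86} S.~N. Ethier and T.~G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FGGR16} P. Friz, B. Gess, A. Gulisashvili and S. Riedel, The Jain--Monrad criterion for rough paths and applications to random Fourier series and non-Markovian H\"ormander theory, \emph{Ann. Probab.} 44 (2016).

\bibitem{FR14} P. Friz and S. Riedel, Convergence rates for the full Gaussian rough paths, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50 (2014).

\bibitem{FV10G} P. Friz and N. Victoir, Differential equations driven by Gaussian signals, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).

\bibitem{H64} P. Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.

\bibitem{HR26} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

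\bibitem{J97} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{K80} T.~G. Kurtz, Representations of Markov processes as multiparameter time changes, \emph{Ann. Probab.} 8 (1980).

\bibitem{K14} T.~G. Kurtz, Weak and strong solutions of general stochastic models, arXiv:1305.6747.

\bibitem{L98} T. Lyons, Differential equations driven by rough signals, \emph{Rev. Mat. Iberoamericana} 14 (1998).

\bibitem{M66} J. Moser, A rapidly convergent iteration method and non-linear partial differential equations, I and II, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966).

\bibitem{RX13} S. Riedel and W. Xu, A simple proof of distance bounds for Gaussian rough paths, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{S16} A.~V. Shaposhnikov, Some remarks on Davie's uniqueness theorem, \emph{Proc. Edinb. Math. Soc.} 59 (2016).

\bibitem{T75} B.~S. Tsirelson, An example of a stochastic differential equation having no strong solution, \emph{Theory Probab. Appl.} 20 (1975).

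\end{thebibliography}

\end{document}
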